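\documentclass[runningheads]{llncs}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,proof}

\spnewtheorem{thm}[theorem]{Theorem}{\bfseries}{\itshape}
\spnewtheorem{lem}[theorem]{Lemma}{\bfseries}{\itshape}
\spnewtheorem{prop}[theorem]{Proposition}{\bfseries}{\itshape}
\spnewtheorem{cor}[theorem]{Corollary}{\bfseries}{\itshape}
\spnewtheorem{defn}[theorem]{Definition}{\bfseries}{\rmfamily}

\newcommand{\HL}{\ensuremath{\mathbf{HL}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\backslash}
\newcommand{\seq}{\vdash}
\newcommand{\rw}{\preccurlyeq}

\title{Hypersequents and the Decision Problem for Non-Commutative Fuzzy Logic}
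\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{The Decision Problem for Non-Commutative Fuzzy Logic}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The hypersequent calculus for G\"odel logic, stripped of its internal
structural rules, characterizes the logic of all residuated chains. The
calculus admits cut elimination, but its decision problem has been open. It is
shown here to be undecidable, together with every logic between it and the
logic of one solvable ordered group. The logic of pseudo-uninorms and the
non-commutative versions of basic and \L ukasiewicz fuzzy logic are undecidable
as well. The question whether totally ordered groups have a decidable
equational theory is answered negatively: no algorithm decides whether a finite
subset of the free group of rank two extends to a two-sided order. On the other
hand, the calculus becomes decidable when contraction, or any other knotted
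rule, is added.
\end{abstract}

\section{Introduction}

Fuzzy logics are the logics of linearly ordered algebras of truth values. Avron
\cite{Avron} found that linearity can be expressed by a structural rule, the
communication rule, once sequents are replaced by hypersequents. Baaz and Zach
\cite{BZ} extended his calculus to the intuitionistic fuzzy logic of Takeuti
and Titani \cite{TT}, and proved that both the cut rule and the density rule
can be eliminated. One of their aims was to open the logic to automated
deduction. The same methods have since been applied to weaker fuzzy logics,
obtained by dropping internal structural rules \cite{MM,MOG}.

At the bottom of this family lies the calculus with no internal structural
rules at all. It consists of the full Lambek calculus and communication, and we
call it \HL. It characterizes the formulas valid in all residuated chains, that
is, the equational theory of semilinear residuated lattices, and it has cut
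elimination \cite{MOG,CGT}. The logic of left-continuous pseudo-uninorms on
$[0,1]$ is a proper extension of it \cite{WZ}, which has been axiomatized by
Wang \cite{Wang19,Wang26}. Because of external contraction, cut elimination
does not bound the search for a proof. Decidability is known in the presence of
weakening, and in the presence of exchange together with a knotted rule such as
contraction; it follows from the constructions of Blok and van Alten
\cite{BvA,vA}. To our knowledge it has remained open for \HL{} itself and for
\HL{} with contraction (see \cite{MPT} for the algebraic background).

The question also has a purely algebraic counterpart. Holland and McCleary
\cite{HM} proved in 1979 that lattice-ordered groups have a decidable
equational theory. Equivalently, one can decide whether a finite subset of a
free group lies in the positive cone of a right order. For totally ordered
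groups, the corresponding problem is to decide whether such a set lies in the
positive cone of a two-sided order. This equivalence is due to Colacito and
Metcalfe \cite{CM}, who leave the problem open; see also \cite{CGMS}. The
closest earlier result is that of Bludov and Glass \cite{BG}, who constructed a
finitely presented orderable group with unsolvable word problem. It concerns
consequences of defining relations. An equation, however, has no hypotheses,
and its failure in an ordered group amounts only to finitely many
\emph{strict} inequalities.

We settle these problems. There is a solvable ordered group $\bG$ such that
every logic between \HL{} and the logic of $\bG$ is $\Sigma^0_1$-hard. This
covers the logic of pseudo-uninorms and the equational theory of ordered
groups. A variant of the proof covers H\'ajek's non-commutative basic fuzzy
logic \cite{Hajek} and its \L ukasiewicz and product extensions. In the other
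direction, \HL{} with any knotted rule has the finite model property and is
decidable. Communication thus reverses the situation for sequent calculi,
where the full Lambek calculus is decidable and its extension by contraction is
not \cite{CH}.

The main step is to show that strict inequalities can do the work of defining
relations. Each relation is required to hold only up to a small error, and four
further inequalities keep all accumulated errors below a fixed bound. For
undecidability alone, this step could be combined with the theorem of Bludov
and Glass. We construct a suitable group directly, which also gives
$\Sigma^0_1$-completeness and solvability. The construction borrows the coding
of counter machines by iterated commutators from Kharlampovich \cite{Kh}, the
use of triangular matrices from Abels \cite{Abels}, and the use of power series
from the Magnus ordering of free groups.

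\section{Syntax and Semantics of Non-Commutative Fuzzy Logic}

Formulas are built from variables and the constant $1$ by the connectives
$\cdot$, $\ld$, $/$, $\land$, and $\lor$. All orders on monoids and groups are
linear and two-sided.

\begin{defn}
An \emph{ordered monoid} is a monoid with a linear order such that $x\le y$
implies $uxv\le uyv$. A \emph{residuated chain} is an ordered monoid with
operations $\ld$ and $/$ satisfying
\[
xy\le z \iff y\le x\ld z \iff x\le z/y .
\]
The connectives $\land$ and $\lor$ are interpreted as minimum and maximum. A
formula is \emph{valid} in a residuated chain if its value is $\ge 1$ under
every valuation. The \emph{logic} of a class of chains is the set of formulas
valid in all its members.
\end{defn}

One often adds a constant $0$ and bounds $\bot$ and $\top$. They do not occur in
the formulas used for our lower bounds, which therefore hold with or without
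them.

An ordered group is a residuated chain with $x\ld z=x^{-1}z$ and $z/y=zy^{-1}$.
Suppose a group has a finite normal series whose factors carry orders preserved
by conjugation. Then it is ordered \emph{lexicographically}: an element is
positive if it is positive in the highest factor in which it is nontrivial.
Direct products are always ordered in this way, with the first factor highest.

\begin{defn}
A \emph{system} $\cS$ is a finite set of formal inequalities $U<V$, where $U$
and $V$ are words in the variables. The empty word is written $1$. A
\emph{solution} of $\cS$ in an ordered monoid is a valuation which makes all
the inequalities true. We write $W\rw W'$ if $W'$ results from $W$ by finitely
many (possibly zero) replacements of a subword $U$ by $V$, where $U<V$ is in
$\cS$. The system is \emph{cyclic} if it contains an inequality $U<V$ with
$V\rw U$.
\end{defn}

If $W\rw W'$, then $W\le W'$ under every solution. Hence a cyclic system has no
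solution in any ordered monoid.

\section{Hypersequents and HL}

\begin{defn}
A \emph{sequent} $\Gamma\seq A$ consists of a finite sequence $\Gamma$ of
formulas and a formula $A$. It holds under a valuation if the product of
$\Gamma$ is $\le A$. A \emph{hypersequent} is a finite multiset of sequents,
separated by bars. It holds if one of its components does.
\end{defn}

The calculus \HL{} has the axioms $A\seq A$ and ${}\seq 1$, and the following
rules.

\noindent External structural rules:
\[
\infer[ew]{G\mid\Gamma\seq A}{G}
\qquad\qquad
\infer[ec]{G\mid\Gamma\seq A}{G\mid\Gamma\seq A\mid\Gamma\seq A}
\]
Logical rules and cut (a side hypersequent $G$, the same in premises and
conclusion, is understood):
\[
\renewcommand{\arraystretch}{2.2}
\begin{array}{c@{\qquad}c}
\infer[{\cdot}\seq]{\Gamma,A\cdot B,\Delta\seq C}{\Gamma,A,B,\Delta\seq C} &
\infer[\seq{\cdot}]{\Gamma,\Delta\seq A\cdot B}{\Gamma\seq A & \Delta\seq B}\\
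\infer[\ld\seq]{\Gamma,\Pi,A\ld B,\Delta\seq C}{\Pi\seq A & \Gamma,B,\Delta\seq C} &
\infer[\seq\ld]{\Gamma\seq A\ld B}{A,\Gamma\seq B}\\
\infer[/\seq]{\Gamma,B/A,\Pi,\Delta\seq C}{\Pi\seq A & \Gamma,B,\Delta\seq C} &
\infer[\seq/]{\Gamma\seq B/A}{\Gamma,A\seq B}\\
\infer[\land\seq]{\Gamma,A_1\land A_2,\Delta\seq C}{\Gamma,A_i,\Delta\seq C} &
\infer[\seq\land]{\Gamma\seq A\land B}{\Gamma\seq A & \Gamma\seq B}\\
\infer[\lor\seq]{\Gamma,A\lor B,\Delta\seq C}{\Gamma,A,\Delta\seq C & \Gamma,B,\Delta\seq C} &
\infer[\seq\lor]{\Gamma\seq A_1\lor A_2}{\Gamma\seq A_i}\\
\infer[1\seq]{\Gamma,1,\Delta\seq C}{\Gamma,\Delta\seq C} &
\infer[cut]{\Gamma,\Pi,\Delta\seq C}{\Pi\seq A & \Gamma,A,\Delta\seq C}
\end{array}
\]
Communication:
\[
\infer[cm]{G\mid\Gamma_1,\Pi_2,\Delta_1\seq A_1\mid\Gamma_2,\Pi_1,\Delta_2\seq A_2}
{G\mid\Gamma_1,\Pi_1,\Delta_1\seq A_1 & G\mid\Gamma_2,\Pi_2,\Delta_2\seq A_2}
\]

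We also consider two kinds of extension. The first is by the density rule
\[
\infer[tt]{G\mid\Gamma,\Pi,\Delta\seq A}{G\mid\Pi\seq p\mid\Gamma,p,\Delta\seq A}
\]
where the variable $p$ does not occur in the conclusion. The second is by
internal structural rules. A \emph{structural inequality} has the form
$W\le W_1\lor\dots\lor W_k$, where $k\ge1$, $W$ and the $W_j$ are words, and
every variable of the $W_j$ occurs in $W$. Its rule infers
$G\mid\Gamma,W',\Delta\seq A$ from the $k$ premises
$G\mid\Gamma,W_j',\Delta\seq A$, where the prime denotes a substitution of
sequences of formulas for the variables. The inequalities $x^m\le x^n$ with
$m\ge1$, $n\ge 0$, and $m\ne n$ are called \emph{knotted}. They include
contraction $x\le x^2$ and weakening $x\le1$. For a set $\cR$ of structural
inequalities, $\HL+\cR$ is \HL{} with the corresponding rules.

The following is standard; we include the short argument.

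\begin{thm}[Soundness and Completeness]\label{sc}
A hypersequent is derivable in $\HL+\cR$ iff it is valid in all residuated
chains satisfying $\cR$. The rule $(tt)$ preserves validity in every densely
ordered residuated chain.
\end{thm}

\begin{proof}
For the soundness of $(cm)$, suppose the premises hold and $G$ does not. The
first displayed component of the conclusion holds if $\Pi_2\le\Pi_1$, and the
second if $\Pi_1\le\Pi_2$. If the conclusion of $(tt)$ fails, then
$(\Gamma\ld A)/\Delta<\Pi$, and any value of $p$ strictly between these
falsifies the premise. The other rules are clearly sound.

Let $H$ be underivable. Extend the set of its components to a maximal set
$\mathcal F$ of sequents from which no derivable hypersequent can be formed. A
sequent $S$ lies outside $\mathcal F$ iff $G\mid S$ is derivable for some $G$
formed from $\mathcal F$. So the complement of $\mathcal F$ contains the axioms
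and is closed under the logical rules, cut, and the rules of $\cR$. By $(cm)$
it contains one of $A\seq B$ and $B\seq A$, for all $A$ and $B$. Its Lindenbaum
algebra is therefore a residuated chain which satisfies $\cR$ and falsifies
$H$. \qed
\end{proof}

On the left of a sequent we read a word as a sequence of variables, and
elsewhere as their product. To a system $\cS=\{U_1<V_1,\dots,U_k<V_k\}$ we
assign the hypersequent and the formula
\[
H(\cS)\;=\;V_1\seq U_1\mid\dots\mid V_k\seq U_k,
\qquad
A(\cS)\;=\;V_1\ld U_1\lor\dots\lor V_k\ld U_k .
\]
A valuation in a residuated chain falsifies $H(\cS)$ iff it gives $A(\cS)$ a
value $<1$ iff it is a solution of $\cS$. The communication rule lets us use
the components of $H(\cS)$ as rewriting rules.

\begin{prop}\label{cyc}
If $\cS$ is cyclic, then $H(\cS)$ and ${}\seq A(\cS)$ have cut-free derivations
in \HL.
\end{prop}

\begin{proof}
Let $H=H(\cS)$, and suppose $V_1\rw U_1$. We derive $H\mid W\seq U_1$ for every
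$W\rw U_1$, by induction on the number of replacements. For every word $U$, the
hypersequent $H\mid U\seq U$ follows from axioms by $(\seq\cdot)$ and $(ew)$.
This settles the case $W=U_1$. If the first replacement turns
$W=\Gamma U_i\Delta$ into $\Gamma V_i\Delta$, we use
\[
\infer[ec]{H\mid\Gamma,U_i,\Delta\seq U_1}{
 \infer[cm]{H\mid V_i\seq U_i\mid\Gamma,U_i,\Delta\seq U_1}
  {H\mid U_i\seq U_i & H\mid\Gamma,V_i,\Delta\seq U_1}}
\]
For $W=V_1$, one more $(ec)$ gives $H$. From $H$ we obtain ${}\seq A(\cS)$ by
$(\cdot\seq)$, $(1\seq)$, $(\seq\ld)$, $(\seq\lor)$, and $(ec)$. \qed
\end{proof}

\section{Undecidability and Orders on Free Groups}

A two-counter machine has a finite set $Q$ of states, including a halting state
$h$. Every other state $q$ carries exactly one instruction, which for some
$i\in\{1,2\}$ has one of the forms
\begin{itemize}
\item[(I)] add one to counter $i$ and go to $q'$;
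\item[(D)] if counter $i$ is positive, subtract one and go to $q'$; otherwise
go to $q''$.
\end{itemize}
A configuration $\kappa=(q,n_1,n_2)$ \emph{halts} if it leads to a
configuration with state $h$. We fix a machine whose set of halting
configurations is $\Sigma^0_1$-complete \cite{Minsky}.

\begin{thm}[Undecidability]\label{main}
There are a countable, densely ordered group $\bG$, solvable of derived length
at most $4$, and systems $\cS_\kappa$, computable from $\kappa$, with the
following properties.
\begin{enumerate}
\item If $\kappa$ halts, then $\cS_\kappa$ is cyclic.
\item If $\kappa$ does not halt, then $\cS_\kappa$ has a solution in $\bG$. The
solution is the same for all such $\kappa$.
\end{enumerate}
\end{thm}

The proof rests on two lemmas. The first replaces defining relations by strict
inequalities. Let $\langle X\mid E\rangle$ be a finite monoid presentation. We
regard $E$ as a symmetric set of pairs of words, and write $=_E$ for the
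congruence it generates. With new variables $c,d,t,u$, form the inequalities
\begin{gather}
d<1,\qquad d^2p<pd\quad(p\in X),\qquad dV<U\quad((U,V)\in E),\tag{A}\\
c<d,\qquad 1<ut,\qquad tdu<d^2,\qquad c<tcu.\tag{B}
\end{gather}

\begin{lem}\label{strict}
Let $W$ and $W'$ be words over $X$ with $W=_EW'$.
\begin{enumerate}
\item In the system \textup{(A)}, $d^mW'\rw W$ for some $m$.
\item In the system consisting of \textup{(A)} and \textup{(B)}, $cW'\rw W$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $p\in X$ we have $d^{2k}p\rw pd^k$. So $d^{2^n}\Gamma\rw\Gamma d$ for
every word $\Gamma$ of length $n$ over $X$. If $W=\Gamma U\Delta$ and
$W'=\Gamma V\Delta$ with $(U,V)\in E$, then
\[
d^{2^n}W'\rw\Gamma dV\Delta\rw W .
\]
The general case follows by induction, since $d^mW'\rw W$ and $d^{m'}W''\rw W'$
give $d^{m+m'}W''\rw W$.

(2) Inserting $ut$ between the letters of $d^k$, we get
$td^ku\rw(tdu)^k\rw d^{2k}$ for $k\ge1$. Hence $t^ndu^n\rw d^{2^n}$, and
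\[
c\rw t^ncu^n\rw t^ndu^n\rw d^{2^n}.
\]
Since $d\rw1$, it follows that $c\rw d^m$ for every $m$. Now apply (1). \qed
\end{proof}

The second lemma provides the presentation. The group in it need only satisfy
the relations; it need not be presented by them.

\begin{lem}\label{group}
There are a finite monoid presentation $\langle X\mid E\rangle$, words
$W_\kappa$ over $X$ computable from $\kappa$, a countable ordered group $\bT$
of derived length at most $4$, and a valuation of $X$ in $\bT$ satisfying $E$,
such that the following hold.
\begin{enumerate}
\item If $\kappa$ leads to $\kappa'$, then $W_\kappa=_EW_{\kappa'}$. If
$\kappa$ halts, then $W_\kappa=_E1$.
\item If $\kappa$ does not halt, then $W_\kappa<1$ in $\bT$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) \emph{The presentation.} We give a group presentation. It becomes a monoid
presentation when formal inverses and their cancellation relations are added.
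Write $g^k=k^{-1}gk$. Let $S=\{\tau,a_1,b_1,a_2,b_2\}$, and for $s\ne\tau$ in
$S$ put
\[
g*s=(g^{-1}g^s)^{\tau^{-1}} .
\]
The generators are $s$ and $\bar s$ for $s\in S$, $x_q$ and $z_q$ for $q\in Q$,
and $y$. The relations say that $\tau$ commutes with all of $S$, that $a_1$ and
$b_1$ commute with $a_2$ and $b_2$, and that for all $s,s'\in S$ and
$q,q'\in Q$
\begin{gather*}
[\bar s,s']=[x_q,s]=[z_q,\bar s]=[y,\bar ss]=1,\\
[x_q,z_{q'}]=[y,z_q]=1,\qquad x_q^y=x_qz_q .
\end{gather*}
In addition there are the machine relations: $z_h=1$, and
\[
z_q=z_{q'}*a_i\quad\text{for (I)},\qquad
z_q*a_i=z_{q'},\quad z_q*b_i=z_{q''}*b_i\quad\text{for (D)}.
\]
For $\kappa=(q,n_1,n_2)$, let $z_\kappa$ result from $z_q$ by applying $*\,a_1$
exactly $n_1$ times, then $*\,b_1$, then $*\,a_2$ exactly $n_2$ times, and then
$*\,b_2$. Let $W_\kappa=z_\kappa^{-1}$.

(2) \emph{Simulation of the machine.} Let $k$ and $l$ be group words in $S$,
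and $\bar k$ and $\bar l$ their barred copies. Barred and unbarred letters
commute, so $y$ commutes with $\bar kk$ and with $\bar ll$. Conjugating
$[x_q,z_{q'}]=1$ by $\bar kl$ shows that $z_{q'}^l$ commutes with
$x_q^{\bar k}$. Conjugating $[y,z_{q'}]=1$ by $\bar ll$ shows that it commutes
with $y$. It therefore commutes with
\[
(x_q^{\bar k})^{-1}(x_q^{\bar k})^y=(x_q^{-1}x_q^y)^{\bar kk}=z_q^k .
\]
So the subgroup generated by all $z_q^k$ is abelian. Under conjugation it is a
right module over the integral group ring of $\langle S\rangle$, and $*\,s$ acts
on it as $(s-1)\tau^{-1}$. The operators with index $1$ commute with those with
index $2$. In $z_\kappa$ we may thus apply the operators of either counter
first. The machine relations now give $z_\kappa=z_{\kappa'}$ whenever $\kappa'$
follows $\kappa$ in one step, and $z_\kappa=1$ whenever the state of $\kappa$
is $h$. This proves the first claim.

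(3) \emph{A module which detects non-halting.} Let
$\Lambda_0=\QQ\langle\alpha,\beta\rangle/(\beta\alpha,\beta^2)$. The monomials
$\alpha^n$ and $\alpha^n\beta$ form a basis of this algebra. Let
$\Lambda=\Lambda_0\otimes\Lambda_0$, with generators $\alpha_i,\beta_i$ for the
$i$th factor. Let $L$ be the right $\Lambda$-module generated by elements $v_q$
$(q\in Q)$ subject to $v_h=0$ and
\[
v_q=v_{q'}\alpha_i\quad\text{for (I)},\qquad
v_q\alpha_i=v_{q'},\quad v_q\beta_i=v_{q''}\beta_i\quad\text{for (D)}.
\]
Put $v_\kappa=v_q\alpha_1^{n_1}\beta_1\alpha_2^{n_2}\beta_2$ for
$\kappa=(q,n_1,n_2)$.

The free $\Lambda$-module on the $v_q$ has a $\QQ$-basis consisting of the
$v_q\mu$, with $\mu$ a basis monomial of $\Lambda$. Define a linear functional
$f$ on it by $f(v_\kappa)=1$ if $\kappa$ does not halt, and $f=0$ on all other
basis elements. Clearly $f(v_h\mu)=0$. Multiply any other defining relation by
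a basis monomial. Then either both sides vanish, or both are basis elements
lacking one of $\beta_1,\beta_2$, or they are $v_\kappa$ and $v_{\kappa'}$ with
$\kappa'$ following $\kappa$ in one step. The machine is deterministic, so in
each case $f$ agrees on the two sides. Hence $f$ is defined on $L$.

The additive group of a rational vector space can be ordered lexicographically
with respect to a basis. Order $\Lambda$ and $\ker f\subseteq L$ in this way,
and extend the latter order to $L$ by declaring $v>0$ if $f(v)>0$. Then
$v_\kappa>0$ whenever $\kappa$ does not halt. These orders need not be
compatible with multiplication.

(4) \emph{Power series.} Let $\Lambda((\eps))$ and $L((\eps))$ be the ring and
the module of formal Laurent series in a central indeterminate $\eps$. Order
both by the sign of the lowest nonzero coefficient. Let $\bK$ be the group of
units generated by $\eps$, $1+\eps\alpha_i$, and $1+\eps\beta_i$ $(i=1,2)$.
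Every element of $\bK$ has lowest coefficient $1$. So multiplication by it, on
either side of $\Lambda((\eps))$ or on the right of $L((\eps))$, preserves
lowest coefficients, and hence the order. In particular, $\bK$ is an ordered
group under the order inherited from $\Lambda((\eps))$.

The ideal $J=\Lambda_0\beta$ of $\Lambda_0$ has square zero, and $\Lambda_0/J$
is commutative. The commutators of
$\langle1+\eps\alpha_i,1+\eps\beta_i\rangle$ thus lie in a copy of the abelian
group $1+J[[\eps]]$. These two subgroups commute with each other and with
$\eps$, so $\bK$ is metabelian.

(5) \emph{The group.} The matrices
\[
\begin{pmatrix}1&v&v'\\0&k&\lambda\\0&0&l\end{pmatrix}
\qquad v,v'\in L((\eps)),\quad\lambda\in\Lambda((\eps)),\quad k,l\in\bK
\]
form a group under matrix multiplication. It has the normal subgroups given by
$k=l=1$, and by $k=l=1$ and $\lambda=0$. The factors of this series are
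$\bK\times\bK$, $\Lambda((\eps))$, and $L((\eps))\times L((\eps))$, so the
derived length is at most $4$. Conjugation by the displayed matrix acts on the
last two factors by
\[
\nu\mapsto k^{-1}\nu l
\qquad\text{and}\qquad
(w,w')\mapsto(wk,\;w\lambda+w'l).
\]
By (4), both maps preserve the order, which on pairs is lexicographic. So the
matrix group is ordered lexicographically.

Send $\tau,a_i,b_i$ to $\eps,1+\eps\alpha_i,1+\eps\beta_i$ in $\bK$. We
interpret each generator by a matrix which differs from the identity in at most
one entry. For $\bar s$ this entry is $k$, and for $s$ it is $l$; in both cases
it is the image of $s$. For $x_q$ it is $v=v_q$, for $z_q$ it is $v'=v_q$, and
for $y$ it is $\lambda=1$. The commutation relations and $x_q^y=x_qz_q$ follow
from the formulas for conjugation. On the matrices having only a nontrivial
entry $v'$, the operators $*\,a_i$ and $*\,b_i$ multiply this entry by
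$\alpha_i$ and $\beta_i$, respectively. So the machine relations hold, and
$z_\kappa$ is the matrix with $v'=v_\kappa$. If $\kappa$ does not halt, then
$z_\kappa>1$ by (3). Let $\bT$ be the subgroup generated by the values of the
generators. \qed
\end{proof}

\begin{proof}[of Theorem \ref{main}]
Take the presentation of Lemma~\ref{group}, and let $\cS_\kappa$ consist of
(A), (B), and $W_\kappa<c$. If $\kappa$ halts, then $W_\kappa=_E1$. So
$c\rw W_\kappa$ by Lemma~\ref{strict}, and $\cS_\kappa$ is cyclic.

Let $\bB$ be the semidirect product of $\QQ^2$ with an infinite cyclic group
$\langle t\rangle$, where
\[
t\,(\gamma,\delta)\,t^{-1}=(\gamma/2,\,4\delta).
\]
Order it lexicographically, first by the exponent of $t$ with $t<1$, then by
$\gamma$, and then by $\delta$. Put $c=(-1,0)$, $d=(0,-1)$, and
$u=t^{-1}d^{-1}$. Then $c<d<1$, and $ut$ is conjugate to $d^{-1}>1$. Moreover,
$tdu=d^3<d^2$ and $tcu=(-1/2,1)>c$. So (B) holds in $\bB$.

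Let $\bG=\bT\times\bB$. It is countable and has derived length at most $4$. It
has no least element above $1$, so it is densely ordered. Evaluate $X$ in the
first factor and $c,d,t,u$ in the second. Then (A) holds, since $d<1$ commutes
with $X$ and the relations $E$ hold in $\bT$. If $\kappa$ does not halt, then
$W_\kappa<1$ in the first factor, and so $W_\kappa<c$. \qed
\end{proof}

\begin{cor}\label{logics}
\begin{enumerate}
\item Derivability of formulas in \HL{} is $\Sigma^0_1$-complete. This remains
true if cut is omitted, if $(tt)$ is added, or if finitely many structural
inequalities true in $\bG$ are added.
\item If $\bG$ embeds as an ordered monoid into some member of a class of
residuated chains, then the logic of the class is $\Sigma^0_1$-hard. This
applies to the ordered groups, the cancellative residuated chains, and the
residuated chains on $[0,1]$.
\item Every class of ordered monoids containing $\bG$ has a $\Sigma^0_1$-hard
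equational theory in the language $\land,\lor,\cdot,1$.
\end{enumerate}
\end{cor}

\begin{proof}
If $\kappa$ halts, then $A(\cS_\kappa)$ is cut-free derivable by
Proposition~\ref{cyc}. Otherwise it fails in $\bG$, and in every residuated
chain into which the ordered monoid $\bG$ embeds. With Theorem~\ref{sc}, this
gives (1) and the first sentence of (2).

It remains in (2) to embed $\bG$ into a chain on $[0,1]$. Consider the downward
closed subsets of $\bG$ without a greatest element, including the empty set.
Since $\bG$ is countable, dense, and without endpoints, their inclusion order
is isomorphic to $[0,1]$. Under elementwise multiplication they form an ordered
monoid with unit $I=\{g:g<1\}$. Multiplication distributes over arbitrary
unions, so this monoid is residuated; that is, it is given by a left-continuous
pseudo-uninorm. The map $g\mapsto gI$ is the required embedding.

For (3), write $\cS_\kappa=\{U_i<V_i:i\le k\}$, take new variables $y_i$, and
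consider
\[
\bigwedge_iV_iy_i\le\bigvee_iU_iy_i .
\]
A valuation in an ordered monoid which falsifies this has $U_iy_i<V_iy_i$ for
all $i$, and so solves $\cS_\kappa$. Conversely, a solution in $\bG$ falsifies
it if we put $y_i=V_i^{-1}$. \qed
\end{proof}

If the class in (2) or (3) is recursively axiomatized in first-order logic, the
problem is $\Sigma^0_1$-complete. In particular, this holds for the equational
theories of semilinear residuated lattices and of representable lattice-ordered
groups. For the latter, two variables suffice.

\begin{cor}\label{free}
Let $F$ be a free group of finite rank at least $2$. The set of finite subsets
of $F$ contained in the positive cone of some order is $\Pi^0_1$-complete.
Moreover, some finite subset of $F$ is contained in the positive cone of an
order, but not in that of any computable order.
\end{cor}

\begin{proof}
Let $\pi$ be a homomorphism from $F$ to an ordered group. We can order $F$ by
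comparing images under $\pi$ and breaking ties with a Magnus order. Thus a
finite set of words is positive in some order of $F$ iff it is positive under
some valuation in an ordered group. By G\"odel's completeness theorem, this
condition is $\Pi^0_1$.

By a theorem of Neumann \cite{Neumann}, every countable ordered group embeds,
as an ordered group, into one with two generators. Apply this to $\bG$, and
choose $\pi$ from $F$ onto the resulting group. Replace each variable of
$\cS_\kappa$ by a fixed preimage in $F$ of its value in the solution of
Theorem~\ref{main}. The set $\{U^{-1}V:(U<V)\in\cS_\kappa\}$ is then positive
in some order of $F$ iff $\kappa$ does not halt.

For the last claim, choose the machine so that it simulates the $n$th program
on input $n$, halts if the output is $0$, and empties its counters and enters a
fixed non-halting configuration $\iota$ if the output is $1$. The halting
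configurations are then recursively inseparable from those leading to $\iota$.
The system consisting of (A), (B), and $W_\iota<c^2$ has a solution in $\bG$,
and so gives, as above, a finite subset of $F$ which is positive in some order.
In any such order, Lemma~\ref{strict} gives $c\le W_\kappa$ if $\kappa$ halts.
If $\kappa$ leads to $\iota$, it gives $cW_\kappa\le W_\iota<c^2$, and so
$W_\kappa<c$. The order is therefore not computable. \qed
\end{proof}

\section{Cancellation and Divisibility}

A residuated chain is \emph{integral} if $1$ is its greatest element, and
\emph{divisible} if it satisfies $x(x\ld y)=x\land y=(y/x)x$. The logic of all
integral chains is decidable, and the inequality $1<ut$ has no solution in
them. Undecidability returns if the chains are also required to be cancellative
or divisible. Let $\bC$ be the negative cone of $\ZZ\times\bG$, that is, the
ordered monoid of its elements $\le1$.

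\begin{thm}\label{integral}
Suppose that every member of a class of residuated chains is cancellative, or
is integral and divisible, and that $\bC$ embeds as an ordered monoid into some
member. Then the logic of the class is $\Sigma^0_1$-hard.
\end{thm}

We use the following theorem of Dvure\v censkij \cite{Dv}. Every integral
divisible chain is an ordinal sum of components. Each component is either the
negative cone of an ordered group, or an interval $[g,1]$ of an ordered group
with the product $\max(xy,g)$. In the ordinal sum the components share only the
element $1$, and the product of elements of different components is their
minimum.

\begin{proof}
We first make the presentation of Lemma~\ref{group} homogeneous. Write $|W|$
for the length of $W$, and let $X'=X\cup\{e\}$ with a new letter $e$. Let $E'$
consist of the relations $pe=ep$ for $p\in X$ and $Ue^{|V|}=Ve^{|U|}$ for
$(U,V)\in E$. By induction on the number of applications of $E$, the equation
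$W=_EW'$ implies $We^i=_{E'}W'e^j$ for some $i$ and $j$. Since $E'$ preserves
length, $|W|+i=|W'|+j$.

Let $\cS'_\kappa$ consist of (A) for $\langle X'\mid E'\rangle$, the
inequalities
\[
c<d,\qquad td<d^2t,\qquad ct<tc,\qquad W_\kappa<ce^{|W_\kappa|},
\]
and the inequalities $pp'<p$ and $pp'<p'$ for all $p,p'\in X'\cup\{c,d,t\}$. We
show that $A(\cS'_\kappa)$ is in the logic of the class iff $\kappa$ halts.

(1) Suppose $\kappa$ does not halt. Evaluate $p\in X$ as $(-1,p)$ and $e$ as
$(-1,1)$, and evaluate $c,d,t$ as $(0,c),(0,d),(0,t)$. Here the second
coordinates are the values used in Theorem~\ref{main}. All these elements are
$<1$, and they satisfy $E'$. We have $tdt^{-1}=d^4<d^2$ and
$tct^{-1}=(-1/2,0)>c$ in $\bB$, and the remaining inequalities are immediate.
So $\cS'_\kappa$ has a solution in $\bC$.

(2) Suppose $\kappa$ halts and $\cS'_\kappa$ has a solution in a cancellative
ordered monoid. Then
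\[
ct^n\le t^nc\le t^nd\le d^{2^n}t^n
\]
for all $n$. Cancelling $t^n$, we get $c\le d^m$ for all $m$. For some $i$ we
have $W_\kappa e^i=_{E'}e^{|W_\kappa|+i}$. So Lemma~\ref{strict}(1) gives
$ce^{|W_\kappa|}e^i\le W_\kappa e^i$. Cancelling $e^i$, we contradict
$W_\kappa<ce^{|W_\kappa|}$.

(3) Suppose $\kappa$ halts and $\cS'_\kappa$ has a solution in an integral
divisible chain. Since $pp'<\min(p,p')$, all variables have their values in one
component. If this is an interval $[g,1]$, the value of a word is the maximum
of $g$ and its value in the group. Now $\max(U,g)<\max(V,g)$ implies $U<V$. So
for either kind of component we obtain a solution in an ordered group, contrary
to (2). \qed
\end{proof}

The theorem applies to the logic of integral cancellative chains, since $\bC$
is one. It applies to the logic of bounded integral divisible chains, which is
the non-commutative basic fuzzy logic $\mathrm{psBL}^r$ of \cite{Hajek}. It
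also applies to the product and \L ukasiewicz extensions of this logic. For the
former, adjoin a zero to $\bC$. For the latter, embed $\bC$ by $g\mapsto(0,g)$
into the interval $[(-1,1),(0,1)]$ of $\ZZ\times(\ZZ\times\bG)$.

\section{Decidability of the Knotted Extensions}

Without communication, knotted rules such as contraction lead to undecidable
word problems \cite{Horcik}. With communication they have the opposite effect.
We regard $\NN$ and $-\NN$ as ordered monoids under addition. Every knotted
inequality fails in one of them.

\begin{thm}[Decidability]\label{dec}
Let $\cR$ be a finite set of structural inequalities, one of which fails in
$\NN$ or in $-\NN$. Then a universal sentence which fails in a residuated chain
satisfying $\cR$ fails in a finite one. Hence the universal theory of these
chains, and derivability in $\HL+\cR$, are decidable.
\end{thm}

We follow the method of Blok and van Alten \cite{BvA}. It requires a
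well-ordering property, which is usually obtained from weakening or from
exchange. The next lemma obtains it from linearity. Call an element $x$
\emph{torsion} if $x^k=x^{k+1}$ for some $k\ge1$.

\begin{lem}\label{wo}
Let $M$ be an ordered monoid generated by a finite set $Y$. If every element of
$Y$ below $1$ is torsion, then $M$ is well-ordered.
\end{lem}

\begin{proof}
We use two standard facts about ordered monoids. Finite unions and finite
products of well-ordered subsets are well-ordered. By Higman's lemma
\cite{Higman}, so is the submonoid generated by a well-ordered set of elements
$\ge1$.

We argue by induction on $|Y|$. If no element of $Y$ is below $1$, the second
fact applies. Otherwise let $n=\min Y<1$, and let $o=n^k=n^{k+1}$. Then $o$ is
idempotent and is the least element of $M$. Let $p=\max(Y\cup\{1\})$. We
distinguish two cases.

(1) $po\ge1$ or $op\ge1$. By symmetry we may assume the former. Then $p>1$, so
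$p\in Y$. The submonoid $M'$ generated by $Y\setminus\{p\}$ is well-ordered by
the induction hypothesis. The set $pM'$ is well-ordered, and its elements are
$\ge po\ge1$. It thus generates a well-ordered submonoid $M''$. Splitting words
before each occurrence of $p$, we see that $M=M'M''$.

(2) $po<1$ and $op<1$. Then $o\le po=poo\le o$, so $po=o$. Likewise $op=o$.
Consider a word over $Y$ with at least $k$ occurrences of $n$. Keep $k$ of them
and replace all other letters by $p$; this does not decrease the value. One of
$pn\le np$ and $np\le pn$ holds. So we can move all occurrences of $n$ to one
end, again without decreasing the value. The result is $op^j$ or $p^jo$ for
some $j$, and these equal $o$. Hence the original word has value $o$. Let $M'$
be the submonoid generated by $Y\setminus\{n\}$, which is well-ordered by the
induction hypothesis. Then
\[
M=\{o\}\cup\bigcup_{r<k}M'(nM')^r ,
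\]
and this is well-ordered. \qed
\end{proof}

\begin{proof}[of Theorem \ref{dec}]
Let $\bA$ be a residuated chain satisfying $\cR$. Suppose that some
$W\le W_1\lor\dots\lor W_k$ in $\cR$ fails in $-\NN$. Substituting suitable
powers of one variable, we find that $\bA$ satisfies
$x^m\le x^{n_1}\lor\dots\lor x^{n_k}$, where $m<n_j$ for all $j$. For $x\le1$
this gives $x^m=x^{m+1}$. If the inequality fails in $\NN$, we find in the same
way that all $x\ge1$ are torsion.

Let a valuation in $\bA$ falsify a quantifier-free formula. Let $Y$ consist of
$1$ and the values of all its subterms, and let $M$ be the submonoid generated
by $Y$. By Lemma~\ref{wo}, applied to the given order or to its reverse, $M$ is
well-ordered or reversely well-ordered.

For $u,v\in M$ and $b\in Y$, put
\[
D(u,v,b)=\{x\in M:uxv\le b\}.
\]
These sets are downward closed, so they form a chain under inclusion. We claim
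that there are only finitely many. Otherwise there is an infinite strictly
monotone sequence $D_i=D(u_i,v_i,b)$ with a fixed $b$. Suppose $M$ is
well-ordered. Then the sequence cannot be decreasing. It cannot be increasing
either, since there are $i<j$ with $u_i\le u_j$ and $v_i\le v_j$, and for these
$D_j\subseteq D_i$. If $M$ is reversely well-ordered, the same argument applies
with the directions exchanged.

Put $x\sqsubseteq y$ if every $D(u,v,b)$ containing $y$ also contains $x$. This
is a preorder which extends $\le$, is compatible with multiplication, and has
finitely many equivalence classes. The quotient $N$ is a finite ordered monoid.
It satisfies $\cR$, being a monotone homomorphic image of $M$. If its least
element is not a zero, adjoin a new least element as a zero. This preserves
$\cR$, because every variable of a structural inequality occurs on its left
side. A finite ordered monoid whose least element is a zero is residuated.

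For $x\in M$ and $b\in Y$ we have $x\sqsubseteq b$ iff $x\le b$, as $D(1,1,b)$
shows. So the quotient map is an order embedding on $Y$, and it preserves $1$,
$\cdot$, $\land$, and $\lor$. If $a$, $b$, and $a\ld b$ are in $Y$, then for
$x\in M$
\[
ax\sqsubseteq b\iff ax\le b\iff x\le a\ld b\iff x\sqsubseteq a\ld b .
\]
Thus the map preserves the left residuals that lie in $Y$, and similarly the
right ones. The given formula therefore fails in the finite chain. (If the
language has $0$, $\bot$, or $\top$, include them in $Y$. With $\bot\in Y$, no
zero needs to be adjoined.)

The residuated chains satisfying $\cR$ are finitely axiomatized in first-order
logic. So their universal theory is recursively enumerable, and by the above so
is its complement. The claim about $\HL+\cR$ follows by Theorem~\ref{sc}. \qed
\end{proof}

\begin{cor}
Let $\cR$ be a finite set of structural inequalities in one variable. Then
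$\HL+\cR$ is decidable if some member of $\cR$ fails in $\ZZ$, and is
$\Sigma^0_1$-complete otherwise.
\end{cor}

\begin{proof}
An inequality in one variable which fails in $\ZZ$ fails in $\NN$ or in $-\NN$,
and Theorem~\ref{dec} applies. If $x^m\le x^{n_1}\lor\dots\lor x^{n_k}$ holds
in $\ZZ$, then $\min_j n_j\le m\le\max_j n_j$. It then holds in every ordered
monoid, and Corollary~\ref{logics} applies. \qed
\end{proof}

For inequalities in several variables, Corollary~\ref{logics} and
Theorem~\ref{dec} leave out the sets $\cR$ which hold in $\NN$ and $-\NN$ but
fail in $\bG$. Exchange is the main example, and we make no claim about it. Our
reduction does not apply there, since in a commutative ordered group (B) forces
$ut<d<1$, contrary to $1<ut$.

\end{document}
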